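# HASTE: Turnstile Heavy Hitters (Small Space and Immediate Answers)

Claude

*Autonomous unpublished manuscript*

*HASTE stands for **H**eavy hitters **A**nd **S**parse recovery, **T**ime **E**fficient.*

**Abstract.** The heavy hitters problem asks for the large entries of a vector $x$ of length $N$ that is presented as a stream of additions and subtractions. With accuracy parameter $k$ and error probability $1/\mathrm{poly}(N)$, it can be solved in $O(k\log N)$ words of memory, which is optimal for $k\le N^{1-\Omega(1)}$, and $O(\log N)$ time per update. With these resources, the best query time known to us is $k\,\mathrm{polylog}(N)$. We reduce it to $O(k)$, the size of the answer. Our data structure reports an $O(k)$-sparse vector that satisfies the $\ell_\infty/\ell_2$ guarantee of CountSketch, and its time bounds hold in the worst case. The main step is a linear sketch with $O(k\log N)$ measurements that is decoded in $O(k\log N)$ time. This also gives $(1+\varepsilon)$-approximate $\ell_2/\ell_2$ compressed sensing in which the number of measurements and the decoding time are both $O(\varepsilon^{-1}k\log N)$. The construction applies, at several scales, the principle behind the GROTESQUE group tests of Cai, Jahangoshahi, Bakshi and Jaggi: isolate an item by hashing, then read its identity from an error-correcting code.

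## I. Introduction

Suppose that a vector $x\in\mathbb Z^N$, initially zero, receives updates $x_i\leftarrow x_i+v$, where $v$ may have either sign. This is the *general turnstile model*. Let $x_{-k}$ be $x$ with its $k$ entries of largest magnitude set to zero, and put
$$\tau=\|x_{-k}\|_2/\sqrt k .$$
Item $i$ is a *heavy hitter* if $x_i\neq0$ and $|x_i|\ge\tau$. A query must return $O(k)$ items that include every heavy hitter. A more informative answer is an $O(k)$-sparse vector $\hat x$ with $\|\hat x-x\|_\infty\le\tau$. This is called the $\ell_\infty/\ell_2$ guarantee.

**Memory:** CountSketch [2] meets this guarantee with probability $1-1/\mathrm{poly}(N)$, using $O(k\log N)$ words and $O(\log N)$ time per update. For $k\le N^{1-\Omega(1)}$ this much memory is necessary [4]. However, CountSketch answers a query by estimating all $N$ entries.

**Decoding complexity:** Faster queries have been studied in three settings.

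- *General signals.* The ExpanderSketch of Larsen, Nelson, Nguyen and Thorup [5] keeps the memory, update time and error probability of CountSketch. Its query time is $k\,\mathrm{polylog}(N)$.
- *Non-negative signals.* Here entries cannot cancel, so one can search a tree of prefixes [3]. For the weaker $\ell_1$ guarantee, Cheraghchi and Nakos [6] obtain optimal memory and query time $O(k\log N)$.
- *Compressed sensing.* Here one decodes once and asks for $\|\hat x-x\|_2\le(1+\varepsilon)\|x_{-k}\|_2$. Gilbert, Li, Porat and Strauss [7] achieve this in sublinear time with $O(\varepsilon^{-1}k\log(N/k))$ measurements; see [9] for the lower bound. Nakos and Song [8] reduce the time to $O(\varepsilon^{-1}k\log^2(N/k))$. The linear-time decoder of [6] solves a weak identification problem, in which some large entries may be missed.

These are the best bounds known to us, and they leave two questions open. Can a sketch of optimal size be decoded in time proportional to its size? Can optimal memory and logarithmic update time be combined with optimal query time?

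### A. Our contributions

We answer both questions affirmatively. Each result below has error probability $N^{-c}$, for any constant $c\ge1$.

- **Linear-time recovery (Theorem 6).** The $\ell_\infty/\ell_2$ guarantee is achieved for real signals with $O(k\log N)$ measurements and $O(k\log N)$ decoding time.
- **Compressed sensing (Corollary 7).** The $\ell_2/\ell_2$ guarantee is achieved with $O(\varepsilon^{-1}k\log N)$ measurements and decoding time. For $k\le N^{1-\Omega(1)}$ this removes the extra logarithm in [8].
- **Streaming (Theorem 8).** Queries take $O(k)$ time, with the memory and update time of CountSketch.

| Scheme | Signals, guarantee | Words | Update time | Query time |
|---|---|---|---|---|
| [2] | general, $\ell_2$ | $O(k\log N)$ | $O(\log N)$ | $O(N\log N)$ |
| [5] | general, $\ell_2$ | $O(k\log N)$ | $O(\log N)$ | $k\,\mathrm{polylog}(N)$ |
| [6] | non-negative, $\ell_1$ | $O(k\log N)$ | $\tilde O(\log N)$ | $O(k\log N)$ |
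| This work | general, $\ell_2$ | $O(k\log N)$ | $O(\log N)$ | $O(k)$ |

We use the word RAM with $\Theta(\log N)$-bit words. In a stream, entries are integers of magnitude $\mathrm{poly}(N)$, and the updates do not depend on the algorithm's random bits. For real signals, arithmetic and comparisons on measurements have unit cost. A one-time set-up, independent of $x$, takes $O(k\log N)+\mathrm{polylog}(N)$ expected time. Logarithms are binary. We assume that $N$ exceeds a suitable constant, since otherwise $x$ can be stored.

Section II outlines the ideas. Section III introduces *locators*, our basic tool, and Sections IV and V give two ways to combine them. Sections VI and VII prove the main results, and Section VIII concludes. The Appendix states the published results that we use.

## II. High-level overview

GROTESQUE [1] distributes items among random pools, uses a multiplicity test to recognize pools with a single defective, and reads that defective's index from an expander code in linear time. Its two-stage version first hashes the items to short *names*, which are distinct on the defectives by the birthday bound.

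This suggests a fast heavy hitters algorithm, but the error probability is an obstacle. With $O(k)$ pools, a given heavy hitter shares its pool with constant probability. Repeating the whole scheme $\Theta(\log N)$ times would use too much memory. We must instead cut the codeword into pieces, isolate the item afresh for each piece, and then work out which pieces belong together.

### A. Locators

We attach an arbitrary $\ell$-bit *label* to every item. A locator recovers the labels of the heavy items from $O(k\ell)$ counters, with error probability $2^{-\ell}$. Our goal is a locator with $\ell=\Theta(\log N)$. We build it in a constant number of steps, each of which loses a constant factor.

### B. Short labels

For $\ell=(\log N)^\gamma$, with $\gamma$ a small constant, we use a version of ExpanderSketch. Its decoder takes polynomial time in $\ell$, so it is a Boolean circuit with at most $\log N$ gates. Bitwise operations evaluate this circuit on $\log N$ instances at once, which makes its cost negligible.

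### C. Long labels

To lengthen the labels, we give each item an $m\times m$ grid of independent names. One locator recovers each row of the grid. One locator recovers each column, together with a piece of a codeword. A single correct row then tells us which column labels belong together.

This method fails only if many locators fail or many cells have collisions. Its error exponent therefore stays proportional to the label length. Its cost is polynomial in $m$, which is affordable once the labels are much longer than $m$.

### D. Streaming

The $\ell_\infty/\ell_2$ guarantee is insensitive to $O(k)$ changed coordinates, provided the changes are stored exactly. It is therefore enough to decode once every $k$ updates. A linear-time decoder adds only $O(\log N)$ time to each update.

### E. Ideas taken from earlier work

Besides [1], we rely on the following. Our calibration follows the tail estimator of [8]. Lemmas 2 and 3 and Section IV adapt components of [5], where the linking of pieces along an expander builds on [10]. Recursive identification appears in [11], and decoding by rows and columns is familiar from tensor codes [12]. Bit slicing [13] and background rebuilding [15] are standard, and Alman and Yu [14] use word-level parallelism to speed up sketch updates.

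The new ingredients are the grid construction, with its linear error exponent, and its combination with these tools.

| Symbol | Meaning |
|---|---|
| $T$, $w_i$ | threshold; weight of item $i$ |
| $\mathcal H$, $\mathcal B$ | heavy items; big items |
| $K$ | upper bound on the total weight |
| $\varphi$, $\ell$ | labelling; label length |
| $E_j(v)$ | piece $j$ of the encoding of $v$ |
| $\rho$, $\alpha$ | rate and decoding radius of the code |

*Table of notation.*

## III. Locators

Fix $x\in\mathbb R^N$ and a threshold $T>0$. The *weight* of item $i$ is
$$w_i=\min\{1,\;300x_i^2/T^2\},$$
and the *load* is $\sum_i w_i$. Define the *heavy* and *big* items by
$$\mathcal H=\{i:|x_i|\ge2T\},\qquad \mathcal B=\{i:w_i=1\}.$$
Then $\mathcal H\subseteq\mathcal B$, and $|\mathcal B|$ is at most the load. A *counter* is a linear form $y$ in $x$ with coefficients in $\{0,\pm1\}$. Its *outcome* is positive if $|y|\ge T$, and negative otherwise.

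Let $K\ge2$. A *$(K,\ell)$-locator* takes a labelling $\varphi:[N]\to\{0,1\}^\ell$, which need not be injective, and chooses counters at random. Its decoder sees only the outcomes and the locator's random bits, and returns a set $\Lambda$ of at most $K$ labels. For every $\varphi$, and every $x$ and $T$ with load at most $K$, we require
$$\varphi(\mathcal H)\subseteq\Lambda\subseteq\varphi(\mathcal B)\tag{1}$$
with probability at least $1-2^{-\ell}$. If (1) does not hold, the locator *fails*.

Each decoder below ends by removing duplicates, and returns the empty set if more than $K$ labels remain. This preserves (1). By padding labels, a $(K,\ell)$-locator also serves for any smaller $\ell$.

A locator is *lean* if it has the following properties.

- It has $O(K\ell)$ counters and is described by $O(\ell)$ words.
- Given $i$ and $\varphi(i)$, the counters containing $x_i$, and its coefficients in them, can be listed in $O(\ell)$ time.

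We always have $\ell=O(\log N)$, so a label occupies $O(1)$ words. Unless stated otherwise, hash functions are uniform and pairwise independent (Fact A), and different functions are chosen independently.

### A. Calibration

We first find a usable threshold.

**Lemma 1.** *Let $K=2\cdot10^6k$. From $O(\log N)$ counters one can compute a number $V\ge0$ in $O(\log N)$ time. With probability at least $1-N^{-c}/3$, there is a threshold $T>0$, determined by $x$ and $V$, such that:*

1. *The load is at most $K$.*
2. *Every heavy hitter lies in $\mathcal H$.*
3. *Any counter $y$ is positive exactly when $y\ne0$ and $8y^2\ge V$.*

*Proof.* Choose a power of two $p$ with $1/(200k)<p\le1/(100k)$. In one trial, sample the items pairwise independently with probability $p$. Estimate the sum of $x_i^2$ over the sample within a factor of $2$, with probability at least $0.99$ (Fact B). Let $V$ be the median of $O(\log N)$ independent trials.

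With probability at least $0.99$, a trial samples none of the top $k$ items. By Markov's inequality, the other sampled items contribute at most $\tau^2$ with probability at least $0.99$. A trial therefore returns at most $2\tau^2$ with probability at least $0.97$.

Suppose $x$ has more than $K$ non-zero entries. By continuity, some threshold $t>0$ gives load exactly $K$. At this threshold, the sampled weight has mean $\mu=pK\ge10^4$ and variance at most $\mu$. It is thus at least $\mu/2$ with probability at least $0.99$. Since $x_i^2\ge w_it^2/300$, the trial returns at least $\mu t^2/1200\ge8t^2$ with probability at least $0.98$.

By the Chernoff bound, the median satisfies the applicable inequalities with probability at least $1-N^{-c}/3$. Assume that it does.

If $V>0$, take $T=\sqrt{V/8}$. Then $2T\le\tau$. The load is at most $K$, because either $T\ge t$ or $x$ has at most $K$ non-zero entries.

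If $V=0$, then $x$ has at most $K$ non-zero entries. Take $T$ to be half the smallest non-zero magnitude of a $\{0,\pm1\}$-combination of the entries of $x$, or $T=1$ if $x=0$. All three claims follow. ∎

### B. Pool tests

Very short labels can be found by exhaustive search.

**Lemma 2.** *For $\ell\ge\log K$ there is a lean $(K,\ell)$-locator whose decoder takes $2^{O(\ell)}$ bit operations and reads only $O(\ell^2)$ of the random bits.*

*Proof.* Hash each item to a name $h(i)$ of $3\ell+1$ bits, and call $(h(i),\varphi(i))$ its *symbol*. Perform $R=6\ell+3$ independent repetitions of the following design. Hash the symbols to $B$ pools, where $B$ is a power of two in $[100K,200K]$. Hash the items to signs $\sigma(i)$. For each pool, keep the counter $\sum_i\sigma(i)x_i$ over its items.

The decoder examines all $2^{4\ell+1}$ symbols. It reports the label in a symbol if the pool of that symbol is positive in most repetitions. It needs only the hash functions from symbols to pools, each of which has $O(\ell)$ bits.

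Let $Q$ be the sum of $w_iw_{i'}$ over ordered pairs $i\ne i'$ with $h(i)=h(i')$. Then $\mathbb E Q\le K^22^{-3\ell-1}\le2^{-\ell-1}$. So $Q<1$ except with probability $2^{-\ell-1}$, and we fix an $h$ for which this holds.

If a symbol belongs to a big item, its other items have total weight below $1/2$. If it belongs to no big item, its total weight $z$ satisfies $z^2\le z+Q$, so $z<2$.

Fix a symbol $s$ and a repetition. With probability at least $0.99$, the items of other symbols in the pool of $s$ have total weight below $1$. In that case, apart from a possible big item with symbol $s$, the pool contains only items that are not big, and their weight is below $3$. Their squares sum to less than $T^2/100$. By Chebyshev's inequality, their signed sum has magnitude below $T$ with probability at least $0.99$.

When both events hold, the outcome is positive if $s$ belongs to a heavy item, and negative if $s$ belongs to no big item. The probability that these events fail in at least half the repetitions is at most $2^R(0.02)^{R/2}\le2^{-R}$. A union bound over the symbols adds less than $2^{-\ell-1}$ to the error probability. ∎

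### C. Random binning

The next lemma reduces the load to the order of the label length.

**Lemma 3.** *Let $17\ell<K\le2^\ell$. From $G=\lceil K/\ell\rceil$ copies of a lean $(17\ell,3\ell)$-locator one obtains a lean $(K,\ell)$-locator. Its decoder takes $O(K\ell)$ time in addition to decoding the copies.*

*Proof.* Assign the items to $G$ bins by a random polynomial of degree below $\ell$, over a prime field of size $\Theta(N+G)$ and at least $\max(N,G)$, with its values reduced modulo $G$. The assignments are $\ell$-wise independent, and each bin has probability at most $2/G$. Apply one copy to each bin, and return the union of the outputs. The copies share their random bits.

Fix a bin, and sum $w_{i_1}\cdots w_{i_\ell}$ over all ordered tuples of distinct items in it. The expectation of this sum is at most $(2K/G)^\ell\le(2\ell)^\ell$. If the bin has load above $17\ell$, the sum is at least $(16\ell)^\ell$. This therefore happens with probability at most $8^{-\ell}$.

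The total error probability is at most $2G\cdot8^{-\ell}\le2^{-\ell}$. There are $O(G\ell^2)=O(K\ell)$ counters, and an item enters only one copy. Sorting the $O(K)$ returned labels takes $O(K\log K)=O(K\ell)$ time. ∎

## IV. Short labels

### A. Overview

We now combine $m$ locators, called *children*, along an expander, as in [5]. We add an acceptance test, because later steps need both inclusions in (1).

We use the following bound. If $q$ independent events each have probability at most $p$, then
$$\Pr[\text{at least }\theta q\text{ of them occur}]\le2^qp^{\theta q}.\tag{2}$$
Here and in Section V, $A$ and $m_0$ are sufficiently large absolute constants, and $c_0>0$ is a sufficiently small one, with $c_0m_0\ge2$.

### B. Formal Description

**Theorem 4.** *Let $m\ge m_0$ be even and $\ell\ge A\log K$. From $m$ independent lean $(K,\ell)$-locators one obtains a locator with the following properties:*

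1. *It is a lean $(K,\lfloor c_0m\ell\rfloor)$-locator.*
2. *Given the children's outputs, its decoder reads no random bits and takes $\mathrm{poly}(mK\ell)$ bit operations.*

Take $\alpha$ from Fact C and $\epsilon_0,C_0$ from Fact E. Fix $\beta>0$ with
$$2\beta\le\epsilon_0,\qquad(4+4C_0)\beta\le\alpha/2 .$$
Let $F$ be the $\Delta$-regular graph on $[m]$ that Fact D provides for $\beta$.

*a) Test design:* For each $j\in[m]$, choose a hash function $h_j$ from items to names of $a=\lfloor\ell/(2\Delta+2)\rfloor$ bits. Encode $\varphi(i)$ into $m$ pieces of $\lfloor\ell/2\rfloor$ bits (Fact C). Child $j$ uses the labelling
$$\psi_j(i)=\big(h_j(i),\;(h_{j'}(i))_{j'\sim j},\;E_j(\varphi(i))\big),$$
where $j'$ ranges over the neighbours of $j$ in $F$. We call the first field the label's *own name*.

*b) Decoding algorithm:*

1. From each child's output, delete all labels whose own name occurs there more than once.
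2. Form a graph whose vertices are the remaining pairs (child, label). Join labels of adjacent children if each records the other's own name correctly. A vertex has at most one neighbour in each adjacent child.
3. Run the algorithm of Fact E with $\epsilon=2\beta$.
4. For each returned set $U$, select one vertex of largest degree from every child that has a vertex in $U$. *Accept* the selection if it spans at least $(1-(2+4C_0)\beta)\Delta m/2$ edges.
5. Decode the pieces of each accepted selection, with zeros for missing pieces, and report the result.

### C. Performance Analysis

*a) Number of counters:* There are $O(mK\ell)$ counters. The children's labels can be computed in $O(m)$ time, so the locator is lean. The code accepts messages of $\lfloor\rho m\rfloor\lfloor\ell/2\rfloor\ge c_0m\ell$ bits.

*b) Decoding complexity:* The graph has at most $mK$ vertices, and every step takes polynomial time.

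*c) Error probability:* Call child $j$ *good* if it does not fail and $h_j$ is injective on $\mathcal B$. Injectivity fails independently for different $j$, with probability at most $K^22^{-a}\le2^{-a/2}$. Conditioned on all the names, the children fail independently, each with probability at most $2^{-\ell}$. By (2), the set $J$ of good children has size at least $(1-\beta)m$, except with probability
$$2^{m-\beta ma/4}+2^{m-\beta m\ell/2}\le2^{-c_0m\ell}.$$
Assume that $|J|\ge(1-\beta)m$. Every label returned by a good child belongs to a unique big item, and none is deleted in step 1.

*Every reported label lies in $\varphi(\mathcal B)$.* Consider an accepted selection. At most $\beta\Delta m$ of its edges touch children outside $J$, so at least $(1-\alpha/2)\Delta m/2$ join good children. By injectivity of the names, both ends of such an edge belong to the same big item.

Let $J_u$ be the set of good children whose selected label belongs to $u$. Fact D gives
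$$(1-\alpha/2)\Delta m\le\sum_u\left(\frac{\Delta|J_u|^2}{m}+\beta\Delta|J_u|\right)\le\Delta\max_u|J_u|+\beta\Delta m.$$
Hence $|J_u|\ge(1-\alpha)m$ for some $u\in\mathcal B$, and the selection decodes to $\varphi(u)$.

*Every label in $\varphi(\mathcal H)$ is reported.* Fix $u\in\mathcal H$, and let $W=\{(j,\psi_j(u)):j\in J\}$. These vertices are all present, and they induce a copy of $F[J]$. An edge leaving $W$ must go to a child outside $J$. Therefore
$$(1-2\beta)\Delta m\le\mathrm{vol}(W)\le\Delta m,\qquad|\partial W|\le\beta\Delta m\le2\beta\,\mathrm{vol}(W).$$
For $X\subseteq W$ and $r=\mathrm{vol}(X)/\mathrm{vol}(W)$, Fact D gives
$$e(X,W\setminus X)\ge\frac{r(1-r)\,\mathrm{vol}(W)^2}{\Delta m}-\frac{\beta\Delta m}{2}\ge\big(r(1-r)-2\beta\big)\mathrm{vol}(W).$$
So $W$ is a $2\beta$-spectral cluster, and some returned set $U$ satisfies $\mathrm{vol}(U\triangle W)\le2C_0\beta\Delta m$.

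A vertex of $W$ that is not selected from $U$ either lies in $W\setminus U$, or loses to a vertex of $U\setminus W$ in the same child whose degree is at least as large. The unselected vertices of $W$ thus have total degree at most $2C_0\beta\Delta m$. The selected vertices of $W$ span at least
$$\Delta m/2-\beta\Delta m-2C_0\beta\Delta m$$
edges, so the selection is accepted. Since degrees are at most $\Delta$, it contains at least $(1-\alpha)m$ vertices of $W$. It therefore decodes to $\varphi(u)$. This proves Theorem 4. ∎

## V. Long labels

### A. Overview

Once the labels are long, each can hold $m$ names. We can then link every row of a grid to every column, and replace clustering by binary search.

### B. Formal Description

Let $C_1\ge2$ be the constant in Fact C.

**Theorem 5.** *Let $m\ge m_0$ and $\ell\ge Am^{C_1}\log K$. From $2m$ independent lean $(K,\ell)$-locators one obtains a locator with the following properties:*

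1. *It is a lean $(K,\lfloor c_0m\ell\rfloor)$-locator.*
2. *Given the children's outputs, its decoder takes $O(K\ell)$ time.*

*a) Test design:* For each cell $(r,s)\in[m]^2$, choose a hash function $h_{rs}$ from items to names of $a=\lfloor\ell/(2m)\rfloor$ bits. Encode $\varphi(i)$ into $m$ pieces of $\lfloor\ell/2\rfloor$ bits. There is one child for each row $r$ and one for each column $s$. Their labellings are
$$\mathrm{row}_r(i)=\big(h_{r1}(i),\dots,h_{rm}(i)\big),$$
$$\mathrm{col}_s(i)=\big(h_{1s}(i),\dots,h_{ms}(i),\,E_s(\varphi(i))\big).$$

*b) Decoding algorithm:* Put $\delta=\alpha/4$. For each row $r$, and each label $(z_1,\dots,z_m)$ returned by that row:

1. In each column $s$, look for a returned label whose $r$-th name is $z_s$. If there is exactly one, take its piece. Otherwise record an erasure.
2. If there are at most $2\delta m$ erasures, fill them with zeros and decode. Row $r$ then *votes* for the resulting label.

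Report every label that receives votes from more than $m/2$ different rows.

### C. Performance Analysis

*a) Number of counters:* There are $O(mK\ell)$ counters. The $m^2$ names take $O(m^2)=O(m\ell)$ time to compute and as many words to describe. The locator is therefore lean. As before, the code accepts messages of $\lfloor c_0m\ell\rfloor$ bits.

*b) Decoding complexity:* Sort the output of each column by each of its $m$ names. The sorting and all searches take $O(m^2K\log K)$ time. There are at most $mK$ decodings, each taking $O(m^{C_1-1})$ word operations. The votes are counted by sorting, in $O(mK\log(mK))$ time. The total is $O(m^{C_1}K\log K)=O(K\ell)$.

*c) Error probability:* Call a cell *bad* if its hash function is not injective on $\mathcal B$. Cells are bad independently, each with probability at most $K^22^{-a}\le2^{-a/2}$. Conditioned on the names, the children fail independently. By (2), at most $\delta^2m^2$ cells are bad and at most $\delta m$ children fail, except with probability
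$$2^{m^2-\delta^2m^2a/2}+2^{2m-\delta m\ell}\le2^{-\delta^2m\ell/16}+2^{-\delta m\ell/2}\le2^{-c_0m\ell}.$$
Here we used $a\ge\ell/(4m)$ and $a\ge4/\delta^2$. Assume that both counts are within these bounds.

Call a row *good* if its child does not fail and it has at most $\delta m$ bad cells. All but at most $2\delta m<m/2$ rows are good.

Fix a good row $r$. Every label it returns is $\mathrm{row}_r(u)$ for some $u\in\mathcal B$. For all but at most $2\delta m$ columns $s$, the child of $s$ does not fail and the cell $(r,s)$ is not bad. In such a column, the only returned label that can have $r$-th name $h_{rs}(u)$ is $\mathrm{col}_s(u)$. The search there gives either the correct piece or an erasure.

Whenever step 2 decodes, at most $2\delta m+2\delta m=\alpha m$ pieces are therefore wrong, and the vote is for $\varphi(u)$.

If $u\in\mathcal H$, then $\mathrm{row}_r(u)$ is returned, and so is $\mathrm{col}_s(u)$ in each of the columns just described. There are then at most $2\delta m$ erasures, and the vote is cast.

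Thus each good row votes for all of $\varphi(\mathcal H)$ and for nothing outside $\varphi(\mathcal B)$. The good rows form a majority, so (1) holds. This proves Theorem 5. ∎

## VI. Sparse recovery in linear time

### A. Overview

We assemble a locator for the labelling $\varphi(i)=i$, and estimate the items that it returns with a CountSketch.

### B. Formal Description

**Theorem 6.** *For every constant $c\ge1$ and all $1\le k\le N$, there is a random matrix $\Phi$ with entries in $\{0,\pm1\}$, together with a decoder, with the following properties:*

1. *For each $x\in\mathbb R^N$, with probability at least $1-N^{-c}$, the decoder maps $\Phi x$ to an $O(k)$-sparse $\hat x$ with $\|\hat x-x\|_\infty\le\|x_{-k}\|_2/\sqrt k$.*
2. *$\Phi$ has $O(k\log N)$ rows, and the scheme uses $O(k\log N)$ words.*
3. *The non-zero entries of any column can be listed in $O(\log N)$ time.*
4. *The decoding time is $O(k\log N)$ in the worst case.*

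*a) Test design:* Let $\gamma>0$ be an absolute constant, fixed below, and set
$$K=2\cdot10^6k,\qquad L=\lceil(c+2)\log N\rceil,\qquad M=\lfloor(\log N)^\gamma\rfloor,$$
$$K_2=\min(K,17L),\qquad K_1=\min(K_2,17M).$$

1. Lemma 2 gives a $(K_1,\ell_0)$-locator with $\ell_0=\lceil A\log(17M)\rceil$.
2. Apply Theorem 4 with the least even $m\ge3M/(c_0\ell_0)$. This gives a $(K_1,3M)$-locator, which we call a *block*.
3. If $K_2>17M$, apply Lemma 3. In either case we now have a $(K_2,M)$-locator.
4. While the label length $\ell$ is below $3L$, apply Theorem 5 with
$$m=\min\Big\{\big\lfloor M^{1/(2C_1)}\big\rfloor,\ \max\big\{m_0,\lceil3L/(c_0\ell)\rceil\big\}\Big\}.$$
5. If $K>17L$, apply Lemma 3. In either case we now have a $(K,L)$-locator.

The hypotheses hold for large $N$. Indeed, $\log K\le L$ and $\log K_2=O(\log\log N)$, so in step 4
$$Am^{C_1}\log K_2\le A\sqrt M\log K_2\le M\le\ell .$$

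The matrix $\Phi$ consists of three independent parts: the counters of Lemma 1, this locator with $\varphi(i)=i$, and a CountSketch (Fact B).

*b) Decoding algorithm:* Compute $V$, and determine all outcomes by the rule in Lemma 1. Decode all the blocks together, as described below. Then undo steps 3 to 5 from the bottom up. For each returned label that is an index $i\in[N]$, let $\hat x_i$ be its CountSketch estimate. Set all other entries to zero.

### C. Performance Analysis

*a) Number of counters:* Every iteration of step 4, except possibly the last, multiplies $\ell$ by $(\log N)^{\Omega(1)}$. The last iteration leaves $3L\le\ell=O(L)$. The construction thus has a constant number of levels, and the final locator is lean. This gives the number of rows and property 3.

Define the *size* of a $(K',\ell)$-locator as $K'\ell$. In every step, the sizes of the children sum to at most a constant times the size of the parent. So the sizes on any one level sum to $O(kL)$. In particular, the number $b$ of blocks satisfies $bK_1M=O(kL)$.

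*b) Decoding complexity:* Above the blocks, each locator takes time at most proportional to its size, by Lemma 3 and Theorem 5. These levels cost $O(kL)$ in total. So do the outcomes and the at most $K$ CountSketch estimates.

It remains to decode the blocks. They all use the same deterministic algorithm. Its input consists of $O(K_1M)$ outcomes and $O(M\log M)$ bits that describe pool hash functions. Its output has $O(K_1M)$ bits. Since $K_1\le17M$ and $\ell_0=O(\log M)$, Lemma 2 and Theorem 4 show that it takes $M^{O(1)}$ bit operations.

It is therefore computed by an efficiently constructible Boolean circuit with at most $M^{C_2}$ gates, inputs included. The constant $C_2$ does not depend on $\gamma$. We now fix $\gamma=1/C_2$, so that the circuit has at most $\log N$ gates.

Divide the blocks into batches of $\lceil\log N\rceil$. For each batch, store one word per wire, whose $j$-th bit is the value of that wire in the $j$-th block. One bitwise operation evaluates a gate for the whole batch. Evaluating all batches costs
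$$O\big(\lceil b/\log N\rceil\log N\big)=O(b+\log N).$$
The bits of the hash functions are packed once, during set-up, into $O(b+\log N)$ words. Packing the outcomes and unpacking the outputs, one bit at a time, costs $O(bK_1M)=O(kL)$. This proves the bounds on time and memory.

*c) Error probability:* Calibration and CountSketch each fail with probability at most $N^{-c}/3$. The threshold $T$ is independent of the locator. Given successful calibration, the locator therefore fails with probability at most $2^{-L}\le N^{-c}/3$.

If none of the three fails, every returned item is estimated within $\tau$. Every other item is not a heavy hitter, so it satisfies $|x_i|\le\tau$. This proves Theorem 6. ∎

The passage to the $\ell_2/\ell_2$ guarantee is the argument of [9].

**Corollary 7.** *For $0<\varepsilon\le1$, there is a scheme with $O(\varepsilon^{-1}k\log N)$ measurements and decoding time that, for each $x\in\mathbb R^N$, returns with probability at least $1-N^{-c}$ a $2k$-sparse $\hat x$ with $\|\hat x-x\|_2\le(1+\varepsilon)\|x_{-k}\|_2$.*

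*Proof.* Let $k'=\lceil5k/\varepsilon\rceil$. If $k'>N$, measure $x$ directly. Otherwise, Theorem 6 with parameter $k'$ gives $z$ with $\|z-x\|_\infty\le\mu$, where $\mu^2=\varepsilon\|x_{-k}\|_2^2/(5k)$.

Let $S$ index the $2k$ entries of $z$ of largest magnitude, and return the restriction $z_S$. Let $P$ index the top $k$ entries of $x$, and put $d=|P\setminus S|\le k$. Then $|S\setminus P|=k+d$. If $t=\min_{i\in S\setminus P}|x_i|$, every $i\in P\setminus S$ has $|x_i|\le t+2\mu$. Hence
$$\|x-z_S\|_2^2-\|x_{-k}\|_2^2\le2k\mu^2+d(t+2\mu)^2-(k+d)t^2\le2k\mu^2+k(4t\mu+4\mu^2-t^2)\le10k\mu^2 .$$
The right side equals $2\varepsilon\|x_{-k}\|_2^2$, and $1+2\varepsilon\le(1+\varepsilon)^2$. ∎

## VII. Heavy hitters in a stream

### A. Overview

We run the decoder in the background on a slightly outdated sketch, and store the recent updates exactly.

### B. Formal Description

**Theorem 8.** *For every constant $c\ge1$ and all $1\le k\le N$, there is a data structure for the general turnstile model with the following properties:*

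1. *At any given time, with probability at least $1-N^{-c}$, a query returns an $O(k)$-sparse $\hat x$ with $\|\hat x-x\|_\infty\le\|x_{-k}\|_2/\sqrt{3k}$. In particular, the support of $\hat x$ contains every heavy hitter.*
2. *It uses $O(k\log N)$ words.*
3. *An update takes $O(\log N)$ time in the worst case.*
4. *A query takes $O(k)$ time in the worst case.*

If $3k>N$, store $x$. Otherwise use the matrix $\Phi$ of Theorem 6 with parameter $3k$. Divide the stream into *epochs* of $k$ updates. Let $x^{(e)}$ be the vector at the end of epoch $e$, and let $z^{(e)}$ be the decoder's output on $\Phi x^{(e)}$, sorted by index. For $e\le0$, all these vectors are zero.

*a) Updates:* Keep the sum $d^{(e)}$ of the updates received in epoch $e$ in a balanced search tree. During epoch $e$, a background job adds $\Phi d^{(e-1)}$ to the stored sketch $\Phi x^{(e-2)}$, and then computes $z^{(e-1)}$. Its work is spread evenly over the $k$ updates of the epoch.

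*b) Queries:* During epoch $e$, return $\hat x=z^{(e-2)}+d^{(e-1)}+d^{(e)}$.

### C. Performance Analysis

*a) Memory and time:* We store one sketch, the decoder's workspace, and a constant number of $O(k)$-sparse vectors. The background job takes $O(k\log N)$ time in the worst case, which is $O(\log N)$ per update. A tree operation takes $O(\log k)$ time. A query merges three sorted lists of length $O(k)$.

*b) Error probability:* The current vector is $x=x^{(e-2)}+d^{(e-1)}+d^{(e)}$. It differs from $x^{(e-2)}$ in at most $2k$ coordinates, so $\|x^{(e-2)}_{-3k}\|_2\le\|x_{-k}\|_2$. By Theorem 6, with probability at least $1-N^{-c}$,
$$\|\hat x-x\|_\infty=\|z^{(e-2)}-x^{(e-2)}\|_\infty\le\|x_{-k}\|_2/\sqrt{3k}.$$
This is smaller than $|x_i|$ for every heavy hitter $i$, so $\hat x_i\ne0$. This proves Theorem 8. ∎

**Note:** The theorem also covers $\ell_p$ heavy hitters for $0<p\le2$, that is, non-zero entries of magnitude at least $\mu=\|x_{-k}\|_p/k^{1/p}$. Every entry of $x_{-2k}$ has magnitude at most $\mu$, so $\|x_{-2k}\|_2^2\le\mu^{2-p}\cdot k\mu^p=k\mu^2$. It suffices to apply Theorem 8 with parameter $2k$.

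## VIII. Conclusion

The guarantee of CountSketch can be decoded in time linear in the size of the sketch. In a turnstile stream, it can be reported in time linear in the size of the answer, with no asymptotic increase in memory or update time.

The constants in our construction are very large, and the decoder relies on bitwise operations on words. We do not claim that $O(\log N)$ update time is optimal. When $k=N^{1-o(1)}$, we have not replaced $\log N$ by $\log(N/k)$ in Corollary 7.

## Appendix: Results used

**Fact A (hashing [19]).** There are uniform, pairwise independent families of functions from $a$-bit strings to $b$-bit strings whose members are described by $O(a+b)$ bits. For $a,b=O(\log N)$, they are evaluated in constant time by a multiplication, an addition and a shift.

**Fact B (standard sketches).** A constant number of counters with four-wise independent signs estimate $\|x\|_2^2$ within a factor of $2$, with probability at least $0.99$ [18]. For any constant $c$, CountSketch [2] uses $O(k\log N)$ counters and $O(\log N)$ words of hash functions, and estimates all entries within $\|x_{-k}\|_2/\sqrt k$ with probability at least $1-N^{-c}/3$. Updating or estimating one entry takes $O(\log N)$ time.

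**Fact C (codes [16]).** There are constants $\rho>0$, $0<\alpha<1/4$ and $C_1\ge2$ such that, for every large $m$, one can construct in polynomial time a binary code of length $m$ with $\lfloor\rho m\rfloor$ message bits and the following circuits:

- an encoding circuit of size $O(m)$;
- a circuit of size $O(m^{C_1-1})$ that corrects any $\alpha m$ errors.

All large lengths are obtained by padding. We apply these circuits bitwise to $b$-bit pieces. A message $v$ of $\lfloor\rho m\rfloor b$ bits then becomes $E_1(v),\dots,E_m(v)$, and is recovered whenever at most $\alpha m$ pieces are wrong. For $b=O(\log N)$, each gate takes constant time.

**Fact D (expanders [17]).** For every $\beta>0$ there is a constant $\Delta$ such that, for every large even $m$, one can construct in polynomial time a $\Delta$-regular graph on $[m]$ whose non-trivial eigenvalues have magnitude at most $\beta\Delta$. By the expander mixing lemma, the number $e(X,Y)$ of ordered adjacent pairs in $X\times Y$ satisfies
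$$\big|e(X,Y)-\Delta|X||Y|/m\big|\le\beta\Delta\sqrt{|X||Y|}.$$

**Fact E (clustering [5]).** In a graph, let $\mathrm{vol}(W)$ be the sum of the degrees in $W$, and let $\partial W$ be the set of edges leaving $W$. Call $W$ an *$\epsilon$-spectral cluster* if $|\partial W|\le\epsilon\,\mathrm{vol}(W)$ and, for every $X\subseteq W$ with $r=\mathrm{vol}(X)/\mathrm{vol}(W)$,
$$e(X,W\setminus X)\ge\big(r(1-r)-\epsilon\big)\mathrm{vol}(W).$$
There are constants $\epsilon_0,C_0>0$ and a polynomial-time algorithm that, given a graph and $\epsilon\le\epsilon_0$, returns disjoint vertex sets such that every $\epsilon$-spectral cluster $W$ has $\mathrm{vol}(U\triangle W)\le C_0\epsilon\,\mathrm{vol}(W)$ for some returned set $U$. Its Cheeger-cut subroutine can be implemented deterministically in polynomial time, and we use such an implementation.
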